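# Minimum Mean Cycle with Real Weights in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find a minimum mean cycle in a directed graph with $m$ arcs and arbitrary real weights in $m^{1+o(1)}$ expected time. This improves Karp's $O(mn)$ bound from 1978 and is optimal up to the factor $m^{o(1)}$. The main result is a strongly polynomial reduction to polylogarithmically many negative-cycle tests. Like the level-set approach of Aravkin, Burke, Drusvyatskiy, Friedlander and Roy, the reduction uses evaluations of only relative accuracy.

## 1. Introduction

Let $G=(V,E)$ be a digraph with $n$ vertices, $m$ arcs and at least one cycle. Each arc $e$ has a real weight $w(e)$ and a transit time $t(e)\in\{0,\dots,T\}$, where $T\le m^{O(1)}$. We assume $t(C)>0$ for every cycle $C$. The task is to compute

$$\lambda^*=\min_C \frac{w(C)}{t(C)}$$

and a cycle attaining it. The case $t\equiv1$ is the **minimum mean cycle problem**.

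### Previous results

Karp [9] solved the minimum mean cycle problem in $O(mn)$ time. Bringmann, Cassis and Fischer [4] record this as the fastest strongly polynomial bound. Improvements are known in special cases:

- For dense graphs, Bringmann, Hansen and Krinninger [5] obtain $n^3/2^{\Omega(\sqrt{\log n})}$.
- For planar graphs, Karczmarz and Sankowski [8] obtain $\tilde O(n^{9/8})$.
- For integer weights of magnitude at most $W$, the weakly polynomial bound $\tilde O(m\log W)$ is known [3, 4].

To my knowledge, no $O(n^{2-c})$ bound with constant $c>0$ was known for general sparse graphs with real weights.

The decision version is negative-cycle detection:

> **Test$(\lambda)$.** Decide whether $\lambda\le\lambda^*$. If so, return a potential $\pi:V\to\mathbb R$ such that $w(e)-\lambda t(e)+\pi(x)-\pi(y)\ge0$ for every arc $e=(x,y)$.

For real weights, Fineman [6] improved the Bellman–Ford bound for this test to $\tilde O(mn^{8/9})$. Hair, Li, Li and Zhang [7] recently reached $m^{1+o(1)}$.

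The standard reductions do not transfer the almost-linear bound to the optimization problem. Bisection uses a number of tests that depends on the weights. Megiddo's parametric search [10] would need a parallel test with almost-linear work and subpolynomial depth, and none is known.

### New results

**Theorem 1.** A Las Vegas algorithm computes $\lambda^*$ and an optimal cycle in $m^{1+o(1)}$ expected time.

This follows from [7] and the next theorem, whose proof does not use [7].

**Theorem 2.** A Las Vegas algorithm computes $\lambda^*$, an optimal cycle, and a potential certifying optimality. In expectation it makes $O(\log^{10}m)$ calls to Test and uses $m\,2^{O(\sqrt{\log m\log\log m})}$ additional time.

**Corollary 3.**

1. In simple planar digraphs, the problem can be solved in $n\,2^{O(\sqrt{\log n\log\log n})}$ expected time.
2. The eigenvalue and an eigenvector of an irreducible real min-plus matrix with $m$ finite entries can be found in $m^{1+o(1)}$ expected time.

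We count arithmetic operations at unit cost. The reduction only adds, subtracts and compares reals, and multiplies or divides them by integers. The results do not cover arbitrary real transit times.

### Relation to level-set methods

Aravkin et al. [2] exchange the objective and the constraint of a convex program. They approach the root of the resulting value function monotonically, using affine minorants obtained from dual certificates. Each evaluation needs only relative accuracy.

For $t\equiv1$, our problem is to maximize $\lambda$ subject to $w(e)+\pi(x)-\pi(y)\ge\lambda$ for all arcs $e=(x,y)$. The exchanged problem fixes a level $u$ and minimizes the constraint violation:

$$v(u)=\min_\pi\max_{e=(x,y)}\bigl(u-w(e)-\pi(x)+\pi(y)\bigr)=u-\lambda^*.$$

Every cycle gives an affine minorant of $v$, whose root is the cycle's mean. The iteration bounds in [2] depend on the numerical data, whereas we use a combinatorial measure of progress. The proof has three parts.

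- **Section 3** optimizes ratios over paths in an acyclic graph. It works recursively, prescribing a slope and solving for the parameter.
- **Section 4** evaluates $v(u)$ to relative accuracy with polylogarithmically many tests, however small $v(u)$ is. This lets us destroy *all* cycles of ratio at least $u$ while keeping the optimal ones.
- **Section 5** chooses each level $u$ so that a feedback arc set halves in expectation.

## 2. Preliminaries

Cycles are simple and directed. A closed walk decomposes into cycles, so its ratio is a weighted average of cycle ratios. Put $B=mT$, so that $1\le t(C)\le B$ for every cycle.

For arc weights $c$ and a potential $p$, write $c_p(e)=c(e)+p(x)-p(y)$ for $e=(x,y)$. Potentials do not change the weights of cycles.

We may assume $G$ is simple, by subdividing with arcs of zero weight and zero time. By deleting or adding isolated vertices, we assume $|V|=2m$. We also assume that $m$ exceeds a sufficiently large constant.

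We use three results from the literature.

**Fact A** ([7, Theorem 1.1]). Single-source shortest paths with real weights can be computed by a Las Vegas algorithm in $m^{1+o(1)}$ time with high probability.

**Fact B** (Bernstein, Nanongkai and Wulff-Nilsen [3, Lemma 1.2]). Given a digraph with nonnegative integer lengths $\ell$ and an integer $D\ge1$, one can compute in $\tilde O(m+n)$ time an arc set $Z$ with these properties.

- Any two vertices in the same strong component after deleting $Z$ are at distance at most $D$, in both directions, in the given digraph.
- $\Pr[e\in Z]=O(\ell(e)\log^2n/D+n^{-10})$ for every arc $e$.

**Fact C** (Saranurak and Wang [11, Theorem 1.2]). Given an undirected graph with $k$ edges and $\phi\in(0,1)$, one can find in $O(k\log^4k/\phi)$ time, with high probability, a partition into clusters with these properties.

- There are $O(\phi k\log^3k)$ edges between clusters.
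- For each cluster $U$ and each $S\subset U$, at least $\phi\min\{\operatorname{vol}S,\operatorname{vol}(U\setminus S)\}$ edges join $S$ to $U\setminus S$.

Here volumes are sums of degrees in the whole graph.

Fact C extends to loops and parallel edges, with a loop contributing two to the degree. Subdivide each edge twice, apply Fact C, and restrict the partition to the original vertices. Every cut of a restricted cluster extends to a cut of the unrestricted cluster with no more crossing edges and no smaller volumes.

## 3. Minimum-ratio paths in acyclic graphs

A *program* of size $N$ defines functions $d_1,\dots,d_N$ of a real parameter $\lambda$. Each $d_i$ is the minimum of one or two *terms*. A term has the form

$$a-s\lambda\qquad\text{or}\qquad d_j(\lambda)+a-s\lambda\quad(j<i),$$

with $a$ real and $s$ a nonnegative integer.

Expanding the definitions writes $d_i$ as a minimum of affine functions, called its *lines*. In particular, $d_i$ is concave. The program is *$S$-bounded* if all its lines have slopes in $[-S,0]$. The *germ* of $d_i$ at $z$ is the line that agrees with $d_i$ immediately to the right of $z$.

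**Lemma 4.** Consider an $S$-bounded program of size $N\le M$, where $1\le S\le M^{O(1)}$. Suppose a real number $z$ is accessible only through queries "is $y\le z$?". All germs at $z$ can be computed deterministically with $O(\log M)$ queries and $N\,2^{O(\sqrt{\log M\log\log M})}$ additional time.

The recursion below is in the spirit of the parametric searches for Monge graphs by Aggarwal, Schieber and Tokuyama [1] and by Schieber [12]. It needs no Monge property.

*Proof.* Define

$$\sigma(y)=-\sum_i d_i'(y^+).$$

This function is nondecreasing and right-continuous, and takes integer values in $[0,NS]$. Call its nonempty level sets *cells*. Every summand of $\sigma$ is nondecreasing, so all germs are constant on a cell. We need two linear-time operations.

**(a) Evaluation.** Given $y$, we can compute the left limit $\sigma(y^-)$ in $O(N)$ time. Evaluate the program in order, breaking ties by slope. Comparing slopes first similarly gives the germs on the first and last cells.

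**(b) Recovering a cell.** Given the germs $g_1,\dots,g_N$ on a cell, we can find its endpoints in $O(N)$ time. Substitute $g_j$ for $d_j$ in every term. Then solve the linear inequalities in $\lambda$ stating that each $g_i$ is at most each of its substituted terms.

To justify (b), note that $g_i$ is identically equal to one of its substituted terms. By induction on $i$, all the inequalities hold at $\lambda$ exactly when $d_i(\lambda)=g_i(\lambda)$ for all $i$. Since $d_i\le g_i$, this is equivalent to $\sum_i d_i(\lambda)=\sum_i g_i(\lambda)$. That equation defines the closure of the cell.

**The search.** If $N=1$, at most one query suffices, at the crossing point of the two terms. Otherwise, use at most one query to check whether $z$ lies in the first cell. If it does not, binary-search for $\sigma(z)$ among the integers in $(\sigma(-\infty),\sigma(+\infty)]$.

To probe an integer $j$, let

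$$z_j=\min\{y:\sigma(y)\ge j\}.$$

Compute the germs at $z_j$ as described below, and use (b) to find its cell $[z_j,z')$, where possibly $z'=\infty$. At most two queries distinguish three cases:

- If $z<z_j$, then $\sigma(z)<j$.
- If $z\ge z'$, then $\sigma(z)>j$.
- Otherwise, we have the germs at $z$.

There are at most $L=\lceil\log_2(MS+1)\rceil+1$ probes, and hence at most $2L+1$ queries.

**Computing the germs at $z_j$.** We have $y\le z_j$ if and only if $\sigma(y^-)<j$. By (a), we can therefore answer queries about $z_j$ ourselves, in $O(N)$ time each.

Fix an integer $\beta\ge2$. Split the program into at most $\beta$ consecutive blocks of sizes $N_i\le\lceil N/\beta\rceil$, and process them in order. In the current block, replace references to earlier blocks by their already computed germs at $z_j$.

The result is an $S$-bounded program whose functions agree with the original ones immediately to the right of $z_j$. Apply the algorithm recursively to it, with hidden point $z_j$. These recursive calls make no queries about $z$.

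**Running time.** Excluding the cost of queries about $z$, the time satisfies

$$\tau(N)\le L\Bigl(\sum_i\tau(N_i)+O(\beta LN)\Bigr),\qquad \sum_iN_i=N.$$

The recursion depth is at most $\lceil\log_\beta M\rceil$. Thus $\tau(N)=O(N\beta L^{2+\lceil\log_\beta M\rceil})$. Take $\beta=\lceil2^{\sqrt{\log M\log\log M}}\rceil$. ∎

**Lemma 5.** Consider an acyclic digraph of size $M$ with real weights and integer transit times in $[0,M^{O(1)}]$. Suppose every path from a given source to a given sink has positive transit time. The minimum ratio of such a path can be computed in $M\,2^{O(\sqrt{\log M\log\log M})}$ time.

*Proof.* Delete the vertices unreachable from the source, and return $\infty$ if the sink is among them. The shortest-path recurrence for weights $w-\lambda t$ is an $M^{O(1)}$-bounded program of size $O(M)$, after splitting minima into binary minima.

Let $z$ be the minimum ratio. Then $y\le z$ exactly when $d_{\rm sink}(y)\ge0$, which can be checked in $O(M)$ time. Lemma 4 gives the germ of $d_{\rm sink}$ at $z$. This line has negative slope, and its root is $z$. ∎

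## 4. Evaluation to relative accuracy

Throughout this section, fix a level $u>\lambda^*$ and put

$$\varepsilon=u-\lambda^*>0,\qquad c=w-ut.$$

We do not know $\varepsilon$. However, Test$(u-\delta)$ answers yes exactly when $\delta\ge\varepsilon$.

**Proposition 6.** With $O(\log^9m)$ expected tests and $\tilde O(m)$ expected additional time, we can compute $\eta>0$ and an integer $K\le2^{O(\log^2m)}$ such that

$$\eta/K\le\varepsilon\le m\eta.$$

### 4.1 Invariants and the quotient graph

Maintain arc sets $X\subseteq A\subseteq E$, a potential $p$, and an integer $K\ge1$ such that:

- **(I1)** $A$ contains every optimal cycle.
- **(I2)** $|c_p(e)|\le K\varepsilon$ for every $e\in A\setminus X$.

Initially $A=X=E$, $p=0$ and $K=1$.

When $X$ becomes empty, return $K$ and $\eta=\max_{e\in A}|c_p(e)|$. By (I2), $\eta\le K\varepsilon$. By (I1), an optimal cycle $C$ gives

$$\varepsilon\le\varepsilon\,t(C)=|c_p(C)|\le m\eta.$$

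It remains to empty $X$ quickly while keeping $K$ small.

Define an undirected multigraph $Q$. Its *nodes* are the connected components of $(V,A\setminus X)$, ignoring directions. Its edges are the $k=|X|$ arcs of $X$. Keep loops and parallel edges, and discard nodes of degree zero.

Each edge $e$ has two *half-edges*. For a half-edge $a$, let $\bar a$ be the other half, $[a]$ its node, and $\deg(a)$ the degree of that node. Set $c_p(a)=c_p(e)$ if $a$ is the tail half of $e$, and $c_p(a)=-c_p(e)$ otherwise.

Apply Fact C to $Q$ with a sufficiently small $\phi=\Theta(\log^{-3}m)$. If $k$ is below an absolute constant, use the connected components instead. With probability at least $1/2$, the partition is *good*, meaning that the expansion condition holds and at most $k/4$ edges join different clusters. Goodness affects only the running time.

### 4.2 Sampling a potential

A *move* from a node $x$ consists of a half-edge $o$ at $x$ and a coin value.

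- If the coin is heads and $\bar o$ is in the same cluster, the move arrives by the half-edge $i=\bar o$ and has weight $c_p(o)$.
- Otherwise, it arrives by $i=o$ and has weight zero.

In both cases the new node is $[i]$.

Uniformly random moves define a lazy reversible Markov chain $P$ on each cluster $U$, with stationary distribution $\mu(x)=\deg(x)/\operatorname{vol}U$. For a good partition its conductance is at least $\phi/2$. Cheeger's inequality [14] gives spectral gap at least $\phi^2/8$. Hence, for

$$R=\lceil8\phi^{-2}\ln(4m)\rceil=O(\log^7m),$$

all $x,r\in U$ satisfy

$$\left|\frac{P^R(x,r)}{\mu(r)}-1\right|\le2m(1-\phi^2/8)^R\le\frac12. \tag{1}$$

A **trial** samples walks from the nodes of each cluster to a common random root. In each cluster it proceeds as follows.

1. Choose a uniformly random half-edge $b$ of the cluster, and put $r=[b]$.
2. Put $I=8Rm$ and $g_0(x)=I\cdot\mathbf 1[x=r]$. For $j=1,\dots,R$, compute the integers
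$$g_j(x)=\Bigl\lfloor\frac1{2\deg(x)}\sum_{\text{moves }x\to y}g_{j-1}(y)\Bigr\rfloor.$$
3. For each pair $(x,j)$ with $j\ge1$ and $g_j(x)>0$, independently choose a move $x\to y$ with probability proportional to $g_{j-1}(y)$.
4. If $g_R(x)>0$, follow these choices from $x$ for $j=R,\dots,1$. This gives a walk $W_x$ ending at $r$. Let $\psi(x)$ be minus its weight. If $g_R(x)=0$, set $\psi(x)=0$.

A trial takes $O(Rm)$ time. We regard $\psi$ as a potential on $V$ that is constant on every component of $A\setminus X$, and zero on discarded components.

Suppose the $j$th move of $W_{[a]}$ leaves by $o_j$ and arrives by $i_j$. Put $i_0=a$ and $o_{R+1}=b$. The *route of $a$* is the list of *turns*

$$(i_0,o_1),\ (i_1,o_2),\ \dots,\ (i_R,o_{R+1}).$$

Each turn is an ordered pair of half-edges at the same node.

**Lemma 7.** Suppose the partition is good. Then every half-edge has a route. Moreover, any fixed turn $(a,a')$ occurs at most $\Gamma/\deg(a)$ times in expectation, summed over all routes, where $\Gamma=4(R+1)$.

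*Proof.* Rounding loses at most one per step. By (1) and $\mu(r)\ge1/(2m)$,

$$g_R(x)\ge IP^R(x,r)-R\ge I\mu(r)/4>0.$$

So all routes exist.

At index $j$, a particular move $x\to y$ is chosen with probability at most

$$\frac1{2\deg(x)}\cdot\frac{g_{j-1}(y)}{g_j(x)}.$$

These ratios telescope along a walk. Let $W$ be a sequence of $R$ moves from $x$ to a node $r_0$, and let $P_0(W)$ be its probability under uniformly random moves. For any half-edge $b_0$ at $r_0$,

$$\Pr[b=b_0,\ W_x=W]\le\frac1{\operatorname{vol}U}\cdot\frac{4P_0(W)}{\mu(r_0)}=\frac{4P_0(W)}{\deg(r_0)}. \tag{2}$$

Consider a reference process that starts with a uniform half-edge $i_0$ of $U$, makes $R$ uniformly random moves, and chooses $o_{R+1}$ uniformly at the final node. For either coin value, $o\mapsto i$ is a bijection on the half-edges of $U$. Hence every $i_j$ is uniform. Each of the $R+1$ turns therefore equals a given turn $(a,a')$ of $U$ with probability $1/(\operatorname{vol}U\cdot\deg(a))$.

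By (2), the law of the route of a uniform half-edge of $U$ is at most four times the reference law, pointwise. Summing over the $\operatorname{vol}U$ starting half-edges proves the claim. ∎

### 4.3 One round

Build $Q$, partition it, and perform a trial. For $e\in X$, let $y_e=|c_{p+\psi}(e)|$. Let $Y$ be the $\lceil k/2\rceil$th smallest of these values, and put

$$K'=8(R+1)mBK,\qquad\delta=Y/K'.$$

Call Test$(u-\delta)$.

- **If the answer is no, flatten.** Set $p\leftarrow p+\psi$ and $K\leftarrow K'$. Remove from $X$, but not from $A$, all arcs with $y_e\le Y$.
- **If the answer is yes, prune.** Let $\pi$ be the returned potential. Delete from both $A$ and $X$ every arc with $|c_\pi(e)|>B\delta$.

Flattening preserves (I2). It does not change $c_p$ on the old set $A\setminus X$. It occurs only when $\delta<\varepsilon$, so $Y<K'\varepsilon$.

Pruning preserves (I1). The numbers $c_\pi(e)+\delta t(e)$ are nonnegative, and their sum on an optimal cycle $C$ is $(\delta-\varepsilon)t(C)\le B\delta$. Thus $-T\delta\le c_\pi(e)\le B\delta$ for every $e\in C$.

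### 4.4 Progress

Flattening at least halves $|X|$. We now show that pruning makes progress by deleting edges of $Q$ or splitting its nodes.

After pruning, call a turn of the old graph $Q$ *intact* if both its half-edges survive and still share a node. Otherwise call it *broken*. Let $\deg'(a)$ be the new degree at $a$, with $\deg'(a)=0$ if $a$ was deleted. Define the *damage*

$$\Delta=\sum_a\Bigl(1-\frac{\deg'(a)}{\deg(a)}\Bigr)=\sum_{(a,a')\text{ broken}}\frac1{\deg(a)}. \tag{3}$$

The equality holds because the new nodes refine the old ones. For a flattening round, set $\Delta=0$ and regard no turn as broken.

**Lemma 8.** Suppose the partition is good and the round prunes. Consider any second trial on the same old graph and partition, giving a potential $\psi'$ and values $y'_e$. Let $e$ be an edge inside a cluster. If the routes of both its half-edges in the second trial contain only intact turns, then $y'_e<Y$.

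*Proof.* Put $q=\pi-p$. For a half-edge $a$, let $q(a)$ be the value of $q$ at its endpoint in $G$.

Since the round prunes, $\delta\ge\varepsilon$. Every surviving arc $f=(x,y)$ of $A\setminus X$ therefore satisfies

$$|q(x)-q(y)|=|c_\pi(f)-c_p(f)|\le B\delta+K\varepsilon\le2BK\delta.$$

The endpoints of an intact turn $(a,a')$ are joined by an undirected path of at most $m$ such arcs. Hence

$$|q(a)-q(a')|\le2mBK\delta. \tag{4}$$

A move of weight $\omega$ that leaves by a surviving half-edge $o$ and arrives by $i$ satisfies

$$|\omega+q(o)-q(i)|\le B\delta, \tag{5}$$

because the expression is either zero or $\pm c_\pi(f)$ for a surviving arc $f$.

Along a route of the second trial from $a$ to the root half-edge $b$, telescoping gives

$$-\psi'([a])+q(a)-q(b)=\sum_{j=1}^R\bigl(\omega_j+q(o_j)-q(i_j)\bigr)+\sum_{j=0}^R\bigl(q(i_j)-q(o_{j+1})\bigr).$$

If all its turns are intact, (4) and (5) bound the absolute value by $3(R+1)mBK\delta$.

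Apply this to both halves of $e$, which have the same $b$, and subtract:

$$|c_{p+\psi'}(e)-c_\pi(e)|\le6(R+1)mBK\delta.$$

The arc $e$ survives, because the first turn of each route is intact. So $|c_\pi(e)|\le B\delta$, and

$$y'_e\le7(R+1)mBK\delta<K'\delta=Y.\qquad∎$$

Define the *score* of a round to be $\mathbf 1[\text{the round flattens}]+4\Gamma\Delta/k$.

**Lemma 9.** Conditional on the past, each round has expected score at least $1/4$.

*Proof.* We use a ghost sample, as in the symmetrization argument of Vapnik and Chervonenkis. Condition on a good partition, and let $s$ be the probability of flattening. For the analysis only, perform an independent second trial, with median $Y'$.

By symmetry, $\Pr[Y'\ge Y]\ge1/2$. Thus, with probability at least $1/2-s$, the actual round prunes and $Y'\ge Y$.

On this event, at least $k/2$ edges satisfy $y'_e\ge Y$. At least $k/4$ of them lie inside clusters. By Lemma 8, each of these has a broken turn in one of its own two routes. So the total number $J$ of occurrences of broken turns in the second trial satisfies

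$$\mathbb E J\ge(1/2-s)k/4.$$

The broken turns are determined by the actual round, which is independent of the second trial. Lemma 7 and (3) therefore give $\mathbb E J\le\Gamma\,\mathbb E\Delta$.

It follows that $s+4\Gamma\,\mathbb E\Delta/k\ge1/2$. The partition is good with probability at least $1/2$, and scores are nonnegative. ∎

*Proof of Proposition 6.* Divide the rounds into phases. A phase starts with $|X|=k_0\ge1$ and ends as soon as $|X|\le k_0/2$. There are at most $1+\log_2m$ phases.

A flattening round ends its phase. Therefore

$$K\le\bigl(8(R+1)mB\bigr)^{1+\log_2m}=2^{O(\log^2m)}.$$

Let $h(d)=\sum_{i=1}^d1/i$ and $\Psi=\sum_a h(\deg(a))$, summed over all half-edges. At the start of a phase, $\Psi\le2k_0h(2m)$. Since $h(d)-h(d')\ge1-d'/d$ for $0\le d'\le d$, pruning decreases $\Psi$ by at least $\Delta$.

Every round in the phase has $k>k_0/2$. So the total score of the phase is always at most $1+16\Gamma h(2m)$. By Lemma 9, the expected number of its rounds is at most four times this quantity, which is $O(\log^8m)$.

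Each round uses one test and $\tilde O(m)$ additional time. Summing over the phases proves the proposition. ∎

### 4.5 Removing all cycles at or above a level

**Lemma 10.** Given $u>\lambda^*$, we can find a set $E_u\subseteq E$ that contains every optimal cycle and in which every closed walk has ratio less than $u$. The expected cost is $O(\log^9m)$ tests and $\tilde O(m)$ additional time.

*Proof.* Apply Proposition 6, and put $\gamma=\eta/(2mBK)$. Bisection of $[\eta/K,m\eta]$, using $O(\log^2m)$ tests, finds $\delta$ with $\varepsilon\le\delta\le\varepsilon+\gamma$.

Let $\pi$ be the potential from Test$(u-\delta)$. Define

$$\rho(e)=c_\pi(e)+\delta t(e)\ge0,\qquad E_u=\{e:\rho(e)\le B\gamma\}.$$

An optimal cycle has $\rho(C)=(\delta-\varepsilon)t(C)\le B\gamma$, so it lies in $E_u$. Any cycle $C\subseteq E_u$ satisfies

$$\frac{w(C)}{t(C)}=u-\delta+\frac{\rho(C)}{t(C)}\le u-\varepsilon+mB\gamma\le u-\frac\varepsilon2.$$

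The claim for closed walks follows by decomposition into cycles. ∎

## 5. The outer iteration

This step combines random sampling, as in the optimization algorithms of Clarkson and Chan, with the principle that digraphs without short cycles have small feedback sets (Seymour [13]).

Maintain $F\subseteq H\subseteq E$ such that $H$ contains every optimal cycle and $H\setminus F$ is acyclic. In particular, $F$ is nonempty. Initially $F=H=E$.

Give length one to the arcs of $F$ and length zero to all others. Fix $D=\Theta(\log^2m)$ large enough that Fact B, applied to any spanning subgraph with these lengths, gives

$$\mathbb E|Z|=O\bigl(|F|\log^2m/D+m^{-9}\bigr)\le|F|/4. \tag{6}$$

For $f\in F$, a *short closed walk through $f$* consists of $f$ followed by a walk in $H$, from the head of $f$ to its tail, of length at most $D$. Let $\lambda_f$ be the minimum ratio of such a walk, or $\infty$ if none exists. Always $\lambda_f\ge\lambda^*$.

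To compute $\lambda_f$, make copies $0,\dots,D$ of $(V,H\setminus F)$, and let each arc of $F$ lead from each copy to the next. Join a source to the head of $f$ in copy zero, using the weight and time of $f$. Join every copy of the tail of $f$ to a sink, with zero weight and time.

This graph is acyclic and has size $O(Dm)$. Its source–sink paths correspond exactly to the short closed walks through $f$, and all have positive transit time. Lemma 5 therefore computes $\lambda_f$ in $m\,2^{O(\sqrt{\log m\log\log m})}$ time.

**The algorithm.** Repeat the following steps.

1. Sample $f_1,f_2,f_3$ independently and uniformly from $F$. Compute $u=\min_i\lambda_{f_i}$.
2. If $u=\infty$, put $H'=H$. Otherwise call Test$(u)$. If the answer is yes, stop. If it is no, put $H'=H\cap E_u$, using Lemma 10.
3. Apply Fact B to $(V,H')$, obtaining $Z$. Let $F_0$ consist of the arcs of $F\cap H'$ whose endpoints lie in the same strong component of $H'\setminus Z$.
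4. Replace $(H,F)$ by $(H',Z\cup F_0)$.

*Proof of Theorem 2.*

**Correctness.** Lemma 10 preserves all optimal cycles. Every cycle in $H'\setminus Z$ contains an arc of $F$, and that arc belongs to $F_0$. Thus the invariants are maintained.

If the algorithm stops, then $\lambda^*\le u\le\lambda^*$. Under the returned potential, all reduced weights $(w-\lambda^*t)_\pi(e)$ are nonnegative, and the optimal cycles are exactly the cycles consisting of arcs of reduced weight zero. Depth-first search finds one.

**Number of iterations.** Let $f\in F_0$. By Fact B, there is a short closed walk through $f$ contained in $H'$. Its ratio is less than $u$, by Lemma 10 if $u$ is finite and trivially otherwise. Thus, with $\lambda_f$ defined at the start of the iteration,

$$F_0\subseteq\{f\in F:\lambda_f<u\}.$$

By symmetry, a fourth independent sample has strictly smaller value than all three actual samples with probability at most $1/4$. So the set on the right has expected size at most $|F|/4$.

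Let $k_i$ be $|F|$ after $i$ iterations, with $k_i=0$ if the algorithm has stopped. Together with (6), we get $\mathbb E k_{i+1}\le\frac12\mathbb E k_i$. Since $F$ is nonempty while the algorithm runs, the probability of running beyond $i$ iterations is at most $m2^{-i}$. The expected number of iterations is therefore $O(\log m)$.

Each iteration uses Lemma 5 three times, and Lemma 10 and Fact B at most once each. The claimed bounds follow.

**Size of numbers.** Each level $u$, and each query point in Section 3, is formed from weights and times of walks of length $\tilde O(m)$. In Section 4, the potential $p$ changes $O(\log m)$ times, each time by sums of at most $R$ terms $\pm c_p(e)$. The integer $K$ and the bisection denominators have $O(\log^2m)$ bits.

Hence every tested level is a linear combination of input weights whose coefficients are rationals with $O(\log^2m)$ bits. Potentials returned by Test are used only to select arcs and to certify the answer. On rational inputs, all numbers therefore have polynomial encoding length, so the reduction is strongly polynomial. ∎

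## 6. Consequences

*Proof of Theorem 1.* To implement Test$(\lambda)$, add a source with zero-weight arcs to every vertex. Run the algorithm of Fact A on the weights $w-\lambda t$, cutting it off at its $m^{1+o(1)}$ time bound. Answer yes only if it returns a potential that passes the required inequalities. A yes answer is always correct, and a wrong no occurs with probability at most $1/m$.

Run the algorithm of Theorem 2 with this implementation. Abort if the number of tests or the additional time exceeds four times its expected bound. With error-free tests, an attempt finishes with probability at least $1/2$, by Markov's inequality. The probability that any test errs during an attempt is $o(1)$.

Finally, verify in linear time that the returned cycle has ratio $u$ and that the returned potential certifies $u\le\lambda^*$. Restart if the attempt fails. The answer is always correct, and the expected number of attempts is constant. ∎

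*Proof of Corollary 3.* For part 1, every test is on the input graph with changed weights. Use the $O(n\log^3n)$ planar algorithm of Fakcharoenphol and Rao [15] in Theorem 2.

For part 2, apply Theorem 1 with $t\equiv1$ to the strongly connected graph of finite entries. Choose a vertex $r$ on an optimal cycle. Let $d(x)$ be the distance from $x$ to $r$ under $w-\lambda^*$, which Dijkstra's algorithm computes using the returned potential. Then

$$\min_y\{w(x,y)+d(y)\}=\lambda^*+d(x).$$

For $x\ne r$, this is the shortest-path recurrence. For $x=r$, it holds because the lightest closed walk through $r$ has weight zero under $w-\lambda^*$. Thus $d$ is an eigenvector with eigenvalue $\lambda^*$. ∎
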